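\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{fact}{Fact}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lem}[propo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hh}{\mathfrak h_n}
\newcommand{\hf}{\hat f_n}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\par\noindent}

\title{Asymptotic normality of the total variation error of the log-concave maximum likelihood estimator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\hf$ be the log-concave maximum likelihood estimator of a density $f$ on the real line. We prove that $\sqrt n\,\|\hf-f\|_1$, after an explicit centring of order $n^{1/10}$, is asymptotically normal, with a positive variance that does not depend on $f$. The assumptions cover the usual smooth, strictly log-concave densities. We also find the almost sure limit law of the error at a uniformly chosen point, and central limit theorems for the $L_q$ errors on compact intervals. The proofs average over independent local windows, and rest on a stability estimate for a fourth order obstacle problem.
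\end{abstract}

\section{Introduction and statement of the results}

In 1985, Groeneboom \cite{G85} stated a limit law for the global error of the Grenander estimator $\tilde f_n$ of a smooth, strictly decreasing density on $[0,1]$:
\begin{equation}\label{gren}
n^{1/6}\Big(n^{1/3}\int_0^1|\tilde f_n-f|-\mu(f)\Big)\to_d\mathcal N(0,\sigma_0^2).
\end{equation}
Here $\mu(f)$ is explicit and $\sigma_0$ does not depend on $f$. A full proof was given in \cite{GHL}, and extensions to other losses and other monotone models in \cite{KL,Durot}. These proofs express the inverse of the estimator as an argmax process, which makes its local character visible.

No such formula is available under a convexity constraint, whose leading example is the log-concave maximum likelihood estimator (see \cite{Walther} and the survey \cite{Sam}). Its characterisation and uniform rates are due to D\"umbgen and Rufibach \cite{DR}. Its limit law at a fixed point was found by Balabdaoui, Rufibach and Wellner \cite{BRW}, building on Groeneboom, Jongbloed and Wellner \cite{GJWa,GJWb}. For global losses, the rate $n^{-2/5}$ was established in \cite{DW,KS}. Normal approximations are known for likelihood ratio statistics under convex constraints in the Gaussian sequence model \cite{HSS}, but they do not apply to this estimator. As far as we know, it has remained open whether (\ref{gren}) has a log-concave counterpart, and even whether the rescaled $L_1$ error converges. We answer both questions. More precisely:
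\begin{itemize}
\item the standardised error at a uniformly chosen point has an almost sure limit law, like the Wiener increments in Wschebor's theorem \cite{W} (Theorem \ref{T1});
\item the analogue of (\ref{gren}) holds on the whole line, with a universal positive variance (Theorem \ref{T2});
\item every $L_q$ error over a compact interval is asymptotically normal (Theorem \ref{T3}).
\end{itemize}

We first fix the notation. Let $X_1,X_2,\ldots$ be independent, with distribution function $F$ and log-concave density $f=e^\varphi$. The estimator $\hf=e^{\hat\varphi_n}$ maximises $\prod_{i\le n}g(X_i)$ over all log-concave densities $g$. Let $\X$ be the interior of the support of $f$. We assume that $\varphi\in C^3(\X)$, and we put
\[
\kappa:=-\varphi'',\qquad p:=F(1-F),\qquad s:=p/f .
\]
Throughout, we assume that for some $A\ge1$
\begin{equation}\label{H}
s|\varphi'|\le A,\qquad A^{-1}p\le s^2\kappa\le A,\qquad s|\kappa'|\le A\kappa\qquad\text{on }\X .
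\end{equation}
These conditions are affine invariant, and the first one holds for every log-concave density. When $\kappa>0$, they only concern the two ends of $\X$. They are satisfied by the normal, logistic and Gumbel laws, and by the gamma, Weibull and beta laws with shape parameters larger than $1$. The standardised error is
\[
e_n(x):=n^{2/5}\,\frac{\hf(x)-f(x)}{\gamma(x)},\qquad\text{where }\gamma:=f^{3/5}\kappa^{1/5}.
\]
Our limits are expressed through the following process. All Wiener processes are two-sided.

\begin{fact}[\cite{GJWa}, Theorem 2.1]\label{F1}
Let $W$ be a Wiener process and $Y(t):=\int_0^tW-t^4/24$. There is a random $C^2$ function $\mathsf H$ on $\R$ such that, almost surely, $\mathsf H''$ is concave, $\mathsf H\le Y$ and $\int(\mathsf H-Y)\,d\mathsf H'''=0$.
\end{fact}

This is the statement of \cite{GJWa} after a change of sign and a Brownian rescaling. The process $Z(t):=\mathsf H''(t)+t^2/2$ is stationary (see \S\ref{S3}), and $Z(0)$ is the limit in law of $e_n(x)$ for fixed $x$ \cite{BRW}. For $q\ge1$, set
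\[
m_q:=\E|Z(0)|^q,\qquad \alpha_q:=q\,\E\big[|Z(0)|^{q-1}\sgn Z(0)\big],\qquad
\Sigma_q:=\int_\R\Cov\big(|Z(0)|^q,|Z(t)|^q\big)\,dt .
\]
We shall see that these constants are finite and that $\Sigma_q>\alpha_q^2$.

\begin{theo}\label{T1}
Almost surely, for every compact interval $I\subset\X$ and every Borel set $B$ with $\P(Z(0)\in\partial B)=0$,
\[
\mathrm{Leb}\{x\in I:\ e_n(x)\in B\}\to\mathrm{Leb}(I)\,\P(Z(0)\in B).
\]
\end{theo}

The second theorem is our main result.

\begin{theo}\label{T2}
The integral $\int\gamma$ is finite, and
\[
n^{1/10}\Big(n^{2/5}\int_\R|\hf-f|-m_1\int_\X f^{3/5}|\varphi''|^{1/5}\Big)\to_d\mathcal N(0,\sigma^2),
\]
where $\sigma^2=\Sigma_1-\alpha_1^2>0$ does not depend on $f$. Moreover $n^{2/5}\,\E\|\hf-f\|_1\to m_1\int\gamma$.
\end{theo}

\begin{theo}\label{T3}
Let $q\ge1$ and let $I\subset\X$ be a compact interval of positive length. Then
\[
n^{1/10}\Big(n^{2q/5}\int_I|\hf-f|^q-m_q\int_I\gamma^q\Big)\to_d
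\mathcal N\Big(0,\ \Sigma_q\int_I\gamma^{2q-2}f-\alpha_q^2\Big(\int_I\gamma^{q-1}f\Big)^2\Big),
\]
and the limiting variance is positive.
\end{theo}

Condition (\ref{H}) excludes densities with log-linear pieces, or with a jump at an end of the support, and we make no claim about them. The proofs have two ingredients.
\begin{itemize}
\item The first is an average over independent windows. Theorem \ref{T1} takes the viewpoint of Varron \cite{V}, who treats the empirical increments in a window at $u$ as one random element, with $u$ distributed under Lebesgue measure. In his work, Poissonisation makes disjoint windows independent, so integrals over $u$ have a small variance. We get a similar independence from the Wiener representation of the Brownian bridge, in which a standard normal variable $\xi$ stands for the fluctuation of the sample size. The comparison up to a factor $2$ used in \cite{GMZ,V} cannot identify a limit law. We therefore compute the effect of $\xi$, by one more average over windows. This produces the term $-\alpha_1^2$.
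\item The second shows that $\hf$ is, to high accuracy, a function of such a window (\S\ref{S2}). It makes quantitative the integration by parts behind the uniqueness proof of \cite{GJWa}, by means of Widman's hole-filling device \cite{Wid}.
\end{itemize}
The use of a strong approximation followed by blocks is modelled on the monotone case \cite{GHL,Durot}. Sections \ref{S3} and \ref{S4} apply the tool of \S\ref{S2} to $Z$ and to $\hf$. The theorems are proved in \S\S\ref{S5}--\ref{S7}.

\section{A stability tool}\label{S2}

This section is deterministic, and its constants $c,C$ are absolute. Let $J$ be an open interval, $V$ a function on $J$ with one-sided limits everywhere, and $a,b:J\to[1/2,2]$ measurable. We call $(Z,G,H)$ a \emph{solution with data} $(V,a,b)$ if $Z,G,H$ are locally Lipschitz, the distribution $\nu:=a\,dt-Z''$ is a nonnegative measure, and
\begin{equation}\label{sol}
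G'=bZ,\qquad H'=G-V\quad\text{a.e.},\qquad H\le0,\qquad H=0\ \text{ on }\operatorname{supp}\nu .
\end{equation}
We write $Z'$ for the right derivative. The same constant may be added to $G$ and $V$. The points of $\operatorname{supp}\nu$ are the \emph{knots}. Since $H$ is maximal at a knot $\tau$,
\begin{equation}\label{knot}
V(\tau-)\le G(\tau)\le V(\tau+).
\end{equation}
For $[-R,R]\subset J$, put
\[
M_R(V):=\sup\Big\{\frac{|V(t)-V(u)|}{1+|t-u|}:\ |u|\le R,\ t\in J\Big\}.
\]
A solution is \emph{$(M,R)$-regular} if $M_R(V)\le M$ and each of the half-lines $(-\infty,-R]$ and $[R,\infty)$ contains a knot.

Bounds on the gaps between knots are a standard step in this subject \cite{GJWb,DR}. We need a pathwise version.

\begin{lem}\label{L1}
There is $C_1\ge1$ with the following property. Let $M\ge1$, $d:=C_1M$ and $R\ge24d$. For an $(M,R)$-regular solution, every closed subinterval of $[-R,R]$ of length $d$ contains a knot, and
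\[
|Z|+|Z'|+|G-V|\le CM^3\quad\text{on }[-R/2,R/2].
\]
\end{lem}

\begin{proof}
Let $(\tau,\tau')$ be a component of the complement of the knot set which meets $[-R,R]$ at a point $u$. Its endpoints are knots. Put $D:=\tau'-\tau$ and $N:=\max_{[\tau,\tau']}|Z|$. After subtracting $V(u)$ from $V$ and $G$, we have $|V|\le M(1+D)$ on $[\tau,\tau']$. By (\ref{knot}), the same bound holds for $|G(\tau)|$ and $|G(\tau')|$.

On this gap $Z''=a$. Hence $Z$ is convex, $\int|Z'|\le4N$, and $\int Z'H'=-\int aH\ge0$. It follows that
\[
\tfrac12\int_\tau^{\tau'}Z^2\le\int_\tau^{\tau'}ZG'=[ZG]_\tau^{\tau'}-\int_\tau^{\tau'}Z'V-\int_\tau^{\tau'}Z'H'\le6NM(1+D).
\]
From $Z''\ge1/2$ we get $N\ge D^2/32$. From $Z''\le2$ we then get $|Z'|\le2N/D+2D\le66N/D$, so that $\int Z^2\ge cDN^2$. Therefore $D^3\le CDN\le CM(1+D)$, and $D<C_1M$ for a suitable $C_1$.

Any subinterval of $[-R,R]$ of length $3d$ now contains knots $\tau<\tau'$ with $\tau'-\tau\ge d$. By (\ref{knot}), $|\int_\tau^{\tau'}bZ|\le5Md$, so it contains a point where $|Z|\le10M$. Fix $|t|\le R/2$, and choose such a point in each of the four intervals $t\pm[2d,5d]$ and $t\pm[6d,9d]$. The function $y\mapsto Z(y)-(y-t)^2$ is concave, and is bounded by $CM^2$ in absolute value at these four points. Its slope is thus at most $CM$ in absolute value between the two inner points. This gives $|Z|+|Z'|\le CM^2$ on $[t-2d,t+2d]$. Finally, take a knot $\tau\in[t-d,t]$. Then
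\[
|G(t)-V(t)|\le|G(t)-G(\tau)|+|G(\tau)-V(t)|\le CM^2d+M(1+d).\qedhere
\]
\end{proof}

The next proposition says that distant data have an exponentially small influence, and that nearby data have a H\"older influence. For Theorems \ref{T2} and \ref{T3}, it is essential that the exponent $2/3$ exceeds $1/2$.

\begin{propo}\label{P1}
Let $M,d,R$ be as in Lemma \ref{L1}. Let $(Z_i,G_i,H_i)$, $i=1,2$, be $(M,R)$-regular solutions with data $(V_i,a_i,b_i)$. If $|V_1-V_2|$, $|a_i-1|$ and $|b_i-1|$ are all at most $\eta$ on $[-R/2,R/2]$, then
\[
\int_{-R/4}^{R/4}|Z_1-Z_2|\le CR^7\big(\eta^{2/3}+e^{-cR/M}\big).
\]
\end{propo}

\begin{proof}
We work on $(-R/2,R/2)$. There Lemma \ref{L1} bounds $|Z_i|$, $|Z_i'|$ and the total mass of $\nu_i$ by $CR^3$.

\step{Step 1: reduction to $a_i=b_i=1$}
Define $r_i$ by $r_i''=a_i-1$ and $r_i(0)=r_i'(0)=0$, so that $|r_i|\le\eta R^2$. Subtract $\int_0^t((b_i-1)Z_i+r_i)$ from both $G_i$ and $V_i$, and then replace $Z_i$ by $Z_i-r_i$. We obtain solutions with coefficients $1$ and with the same $H_i$ and $\nu_i$. The new data satisfy $|V_1-V_2|\le\bar\eta:=C\eta R^4$. If $\bar\eta>1$, the claim follows from the bound on $|Z_i|$. So we assume $\bar\eta\le1$.

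\step{Step 2: an energy inequality}
Denote by $z,g,h,v$ the differences of the two functions $Z_i,G_i,H_i,V_i$. Then $g'=z$, $h'=g-v$ and $z''=\nu_2-\nu_1$. By (\ref{sol}),
\[
h\,z''=H_1\nu_2+H_2\nu_1\le0 .
\]
For a smooth $\chi\ge0$ with compact support, integration by parts gives
\begin{align}
\int\chi z^2&=-\int(\chi z)'(h'+v)=\int\chi h\,z''(dt)-\int z\,(2\chi'h'+\chi''h)-\int(\chi z)'v\nonumber\\
&\le\int|z|\,\big(2|\chi'h'|+|\chi''h|\big)+\bar\eta\int|(\chi z)'| .\label{en}
\end{align}

We have $h\ge0$ at the knots of the first solution, and $h\le0$ at those of the second. So $h$ has a zero in every closed interval of length $d$. An interval $\Delta$ of length $3d$ thus contains two distinct zeros of $h$. Between them $\int(g-v)=0$, so $|g|\le\bar\eta$ at some point of $\Delta$. Consequently
\begin{equation}\label{poin}
|h'|\le2\bar\eta+\int_\Delta|z|\quad\text{and}\quad|h|\le3d\Big(2\bar\eta+\int_\Delta|z|\Big)\qquad\text{on }\Delta .
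\end{equation}

\step{Step 3: hole filling}
Put $E(\rho):=\int_{-\rho}^\rho z^2$. Let $R/4\le\rho$ and $\rho':=\rho+3d\le R/2$. Choose $0\le\chi\le1$ equal to $1$ on $[-\rho,\rho]$ and supported in $(-\rho',\rho')$, with $|\chi'|\le C/d$ and $|\chi''|\le C/d^2$. By (\ref{poin}) and the Cauchy--Schwarz inequality, the first term in (\ref{en}) is at most $C(E(\rho')-E(\rho))+C\bar\eta^2$.

If $\bar\eta=0$, the second term vanishes. Otherwise put $r:=\bar\eta^{1/3}$, and cut $(-\rho',\rho')$ into intervals $\Gamma$ with lengths in $[r/2,r]$. On each of them, $z$ has a chord of slope at most $Cr^{-2}\int_\Gamma|z|$ in absolute value. The derivative $z'$ differs from that slope by at most $|z''|(\Gamma)$. Hence $\int_\Gamma|z'|\le Cr^{-1}\int_\Gamma|z|+r|z''|(\Gamma)$. Summing over $\Gamma$,
\[
\bar\eta\int|(\chi z)'|\le C\bar\eta r^{-1}\sqrt{R\,E(\rho')}+C\bar\eta rR^3\le\tfrac12E(\rho')+CR^3\bar\eta^{4/3}.
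\]
Altogether, $(1+C)E(\rho)\le(\frac12+C)E(\rho')+C'R^3\bar\eta^{4/3}$. We iterate this inequality $\lfloor R/(12d)\rfloor$ times and use $E(R/2)\le CR^7$. This yields
\[
E(R/4)\le CR^7e^{-cR/M}+CR^3\bar\eta^{4/3}.
\]
The Cauchy--Schwarz inequality and the bound on $r_i$ complete the proof.
\end{proof}

\section{The limit process}\label{S3}

In this section $J=\R$ and $a=b=1$. Fact \ref{F1} provides a solution for $V=W$, namely $Z=\mathsf H''+t^2/2$, $G=\mathsf H'+t^3/6$ and $H=\mathsf H-Y$. The variable $\sup_t|W(t)|/(1+|t|)$ has Gaussian tails. A union bound over unit intervals therefore gives
\begin{equation}\label{tail}
\P(M_R(W)>M)\le CRe^{-cM^2},\qquad R\ge1 .
\end{equation}
In particular $M_R(W)=O(\sqrt R)$ almost surely.

Let $V$ be a continuous path with $M_R(V)=O(\sqrt R)$. Any solution has knots in every half-line: otherwise $Z''=1$ on a half-line, where $H(t)\sim t^4/24$ would contradict $H\le0$. Proposition \ref{P1}, with $\eta=0$ and $R\to\infty$, then shows that $Z$ is unique. We denote it by $\cZ(V)$. Two copies of $Z$ that are conditionally independent given $W$ must coincide, so $\cZ(W)$ is a measurable function of $W$. By uniqueness, $\cZ$ commutes with translations, so $Z$ is stationary. Uniqueness also gives
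\begin{equation}\label{shift}
\cZ(V+\theta t)=\cZ(V)+\theta,\qquad\theta\in\R .
\end{equation}

Call $V$ a \emph{drifted path} if $V=W+\theta\int_0^\cdot\mathbf 1_\Gamma$, where $W$ is a Wiener process, $\theta$ is a constant, and $\Gamma$ is a bounded interval or $\R$. A solution then exists almost surely, by the Cameron--Martin theorem or by (\ref{shift}).

\begin{lem}\label{L2}
Let $V,V^*$ be drifted paths on one probability space, with drifts at most $\theta_0$ in absolute value, and let $Z,Z^*$ be their solutions. For $r\ge1$ and $t\in\R$, and with constants depending only on $r$ and $\theta_0$:
\begin{itemize}
\item[(i)] $\|Z(t)\|_r+\|G(t)-V(t)\|_r\le C$;
\item[(ii)] if $V$ and $V^*$ have the same increments on $[t-R,t+R]$, then $\|Z(t)-Z^*(t)\|_r\le Ce^{-c\sqrt R}$.
\end{itemize}
\end{lem}

\begin{proof}
We may take $t=0$ and $R$ large. By (\ref{tail}), both solutions are $(\sqrt R,R)$-regular outside an event of probability $Ce^{-cR}$. Lemma \ref{L1} then bounds $|Z|$, $|Z'|$ and $|G-V|$ by $CR^{3/2}$ on $[-1,1]$. As $R$ is arbitrary, this proves (i).

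In case (ii), Proposition \ref{P1} gives $\int_{-1}^1|Z-Z^*|\le Ce^{-c\sqrt R}$ outside the same event. Since $Z-Z^*$ is $CR^{3/2}$-Lipschitz on $[-1,1]$, a bound of the same form holds for $|Z(0)-Z^*(0)|$. The exceptional event is handled by (i) and H\"older's inequality.
\end{proof}

Let $\Psi$ be a Lipschitz function or the function $|\cdot|^q$. By H\"older's inequality, (ii) also holds for $\Psi(Z(t))-\Psi(Z^*(t))$. Let $\mathcal F$ be generated by the increments of $W$ on an interval containing $[t-R,t+R]$. Resampling the increments outside that interval, we obtain
\begin{equation}\label{loc}
\big\|\Psi(Z(t))-\E[\Psi(Z(t))\mid\mathcal F]\big\|_2\le Ce^{-c\sqrt R}.
\end{equation}

\begin{lem}\label{L3}
The law of $Z(0)$ has no atom.
\end{lem}

\begin{proof}
Suppose that $H(0)=0$. Since $H\le0$ is $C^1$, we have $G(0)=W(0)=0$, so $G(t)=O(t)$ near $0$. Then $H\le0$ forces $\int_0^tW\ge-O(t^2)$ as $t\downarrow0$. But $\liminf_{t\downarrow0}t^{-3/2}\int_0^tW<0$ almost surely, by scaling and Blumenthal's law. So $\P(H(0)=0)=0$, and the same holds at each fixed time.

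By Fubini's theorem, the closed set $\{H=0\}$ is almost surely Lebesgue null. Outside it $Z''=1$, so $Z$ takes any given value at most countably often there. The claim follows from stationarity and Fubini's theorem.
\end{proof}

\begin{propo}\label{P2}
Let $\Psi=|\cdot|^q$ and $S_L:=\int_0^L(\Psi(Z)-m_q)\,dt$. As $L\to\infty$,
\[
L^{-1}\Var S_L\to\Sigma_q,\qquad L^{-1}\Cov(S_L,W(L))\to\alpha_q .
\]
Moreover $\Sigma_q>\alpha_q^2$.
\end{propo}

\begin{proof}
By (\ref{loc}), $|\Cov(\Psi(Z(0)),\Psi(Z(t)))|\le Ce^{-c\sqrt{|t|}}$. This gives the first limit.

For the second, put $\theta:=L^{-2}$ and $\mathcal E:=\exp(\theta W(L)-\theta^2L/2)$. Let $t\in[L^{1/4},L-L^{1/4}]$. By the Cameron--Martin theorem, Lemma \ref{L2}, (\ref{shift}) and Lemma \ref{L3},
\[
\E[\mathcal E\,\Psi(Z(t))]=\E\Psi(Z(0)+\theta)+O(e^{-cL^{1/8}})=m_q+\theta\alpha_q+o(\theta).
\]
Since $\|\mathcal E-1-\theta W(L)\|_2=O(\theta^2L)$, we get $\Cov(\Psi(Z(t)),W(L))\to\alpha_q$ uniformly in such $t$. The remaining $t\in[0,L]$ contribute $O(L^{3/4})$ to $\Cov(S_L,W(L))$.

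For the strict inequality, take $\theta:=3(m_q+1)^{1/q}$. For $N>0$, let $Z^\pm:=\cZ(W\pm\theta\int_0^\cdot\mathbf 1_{[0,N]})$, and put
\[
\varrho(t):=\tfrac12\E\Psi(Z^+(t))+\tfrac12\E\Psi(Z^-(t))-m_q .
\]
By Lemma \ref{L2}(ii), $\varrho$ is integrable, and the integral of $|\varrho|$ outside $[-N,2N]$ is bounded uniformly in $N$. By $G'=Z$ and Lemma \ref{L2}(i), $\E\int_{-N}^{2N}Z^\pm=\pm\theta N+O(1)$. Jensen's inequality then gives $\int_{-N}^{2N}\varrho\ge3N(1-o(1))$. We may therefore fix $N$ such that $\bar\varrho:=\int_\R\varrho>0$.

Now define
\[
\Lambda_j:=e^{-\theta^2N/2}\cosh\big(\theta\,[W((j+1)N)-W(jN)]\big)-1 .
\]
These variables are independent, identically distributed and centred. They are even functions of $W$, hence uncorrelated with $W$. By the Cameron--Martin theorem, $\E[\Lambda_j\Psi(Z(t))]=\varrho(t-jN)$. Thus, as $k\to\infty$,
\[
\Cov\Big(S_{kN}-\alpha_qW(kN),\ \sum_{0\le j<k}\Lambda_j\Big)=k\bar\varrho+o(k).
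\]
The Cauchy--Schwarz inequality and the two limits above give $\Sigma_q-\alpha_q^2\ge\bar\varrho^{\,2}/(N\Var\Lambda_0)>0$.
\end{proof}

\section{Coupling the estimator with independent windows}\label{S4}

From now on, constants may depend on $A$, $q$ and $I$, and $n$ is large. Let $\mathbb F_n$ be the empirical distribution function and $\hat F_n$ the distribution function of $\hf$. Put $\hh^2:=\int(\hf^{1/2}-f^{1/2})^2$. We use three known results.

\begin{fact}[\cite{DR}, Theorems 2.1 and 2.4]\label{F2}
The function $\hat\varphi_n$ is concave and piecewise linear on $[\min_iX_i,\max_iX_i]$, and equals $-\infty$ outside. On that interval, $\mathcal H(y):=\int_{-\infty}^y(\hat F_n-\mathbb F_n)$ is nonpositive, and it vanishes wherever $\hat\varphi_n$ changes slope.
\end{fact}

\begin{fact}[\cite{CS}, Theorem 4, and \cite{KS}, Theorem 5]\label{F3}
We have $\hh\to0$ almost surely, and $\E\hh^2=O(n^{-4/5})$.
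\end{fact}

\begin{fact}[\cite{KMT}, Theorem 3]\label{F4}
For each $n$, the sample can be coupled with a Brownian bridge $B$ so that $\sup|\sqrt n(\mathbb F_n-F)-B\circ F|\le Cn^{-1/2}\log n$ with probability at least $1-n^{-3}$.
\end{fact}

We remove the constraint on the sample size as follows. If $\xi$ is standard normal and independent of $B$, then $B(u)+\xi u$ is a Wiener process on $[0,1]$. After enlarging the space, there is thus a Wiener process $W$ on $\R$ with
\begin{equation}\label{bridge}
B(F(y))=\int_{-\infty}^y\sqrt f\,dW-\xi F(y),\qquad\xi=\int_\R\sqrt f\,dW .
\end{equation}

The local scales are the following functions on $\X$:
\[
\ell:=(nf\kappa^2)^{-1/5},\qquad\varepsilon:=\kappa\ell^2,\qquad\omega:=\sqrt{f\ell},\qquad\lambda:=\ell/s,\qquad k:=s^2\kappa .
\]
They satisfy
\begin{equation}\label{id}
\begin{gathered}
\sqrt n\,\omega\varepsilon=1,\qquad f\varepsilon=n^{-2/5}\gamma,\qquad\omega=n^{1/10}\gamma\ell,\qquad\gamma=fk^{1/5}p^{-2/5},\\
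\lambda=(npk^2)^{-1/5},\qquad\varepsilon=k\lambda^2,\qquad\omega^2=p\lambda .
\end{gathered}
\end{equation}
By (\ref{H}), $|s'|\le1+A$, and $s|g'|\le Cg$ for each $g\in\{f,\kappa,p,s,\gamma,\ell,\lambda\}$. So there is $c_0>0$ such that, for these $g$,
\begin{equation}\label{reg}
\Big|\frac{g(y)}{g(x)}-1\Big|\le C\,\frac{|y-x|}{s(x)}\le\frac1{10}\qquad\text{whenever }|y-x|\le3c_0s(x).
\end{equation}
Such points $y$ lie in $\X$, because $p$ stays away from $0$ between $x$ and $y$.

\begin{lem}\label{L4}
There is $c_1>0$ such that the following holds whenever $\hh^2\le c_1p(x)^3$. The function $\psi:=\hat\varphi_n-\varphi$ satisfies $|\psi(y)|\le1/10$ for $|y-x|\le c_0s(x)$, and $\hat\varphi_n$ changes slope in each of the two intervals $x\pm s(x)(c_0/2,c_0)$.
\end{lem}

\begin{proof}
View $\psi$ as a function of $u=(y-x)/s(x)$. We have $(e^{\psi/2}-1)^2\ge c\min(\psi^2,1)$ and $fs=p$. So (\ref{reg}) gives
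\begin{equation}\label{small}
\int_{-3c_0}^{3c_0}\min(\psi^2,1)\,du\le Cc_1p(x)^2 .
\end{equation}
Fix $\delta\le\min(c_0/4,1)$. If $c_1$ is small, every subinterval of length $\delta$ contains a point where $|\psi|\le\delta$. The function $\psi-Au^2$ is concave. Using four such points, near $\pm2c_0$ and $\pm3c_0$, we see that $\psi$ is finite and $C$-Lipschitz on $[-c_0,c_0]$, with $C$ independent of $\delta$. Hence $|\psi|\le(C+1)\delta\le1/10$ there, if $\delta$ is small.

Suppose that $\hat\varphi_n$ were linear on one of the two intervals. Then $\psi''\ge0.9\,p(x)/A$ on it. Testing against a fixed bump function gives $\int\psi^2\,du\ge c\,p(x)^2$ on that interval. For small $c_1$, this contradicts (\ref{small}).
\end{proof}

We now define the windows. Let $L:=\lceil\log^3n\rceil$, and let $T_n$ be the interval $\{p\ge n^{-1/4}\}$. By (\ref{H}) and (\ref{id}),
\begin{equation}\label{size}
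cn^{-1/5}\le\lambda\le Cn^{-1/20},\qquad\omega\le Cn^{-1/10}\qquad\text{on }T_n .
\end{equation}
Put $x_0:=\min T_n$, $x_{j+1}:=x_j+L\ell(x_j)$ and $I_j:=[x_j,x_{j+1}]$, for as long as $I_j\subset T_n$. A subscript $j$ denotes evaluation at $x_j$. By (\ref{reg}), $\int_{I_j}f=(1+o(1))L\omega_j^2$ uniformly in $j$. So there are at most $n$ blocks, and their union $T$ satisfies $\int_{T^c}f\le Cn^{-1/4}$. Let
\[
W_j(t):=\ell_j^{-1/2}\big(W(x_j+\ell_jt)-W(x_j)\big),\qquad Z_j:=\cZ(W_j).
\]
Each $W_j$ is a Wiener process.

\begin{propo}\label{P3}
There is an event $\mathcal G_n$ of probability at least $1-n^{-2}$ on which $|\xi|\le\log n$ and on which, for every $j$ with $\hh^2\le c_1p_j^3$,
\begin{gather*}
\sup_{0\le t\le L}\big(|e_n(x_j+\ell_jt)|+|Z_j(t)|\big)\le\log^Cn,\\
\int_0^L\big|e_n(x_j+\ell_jt)-Z_j(t)+\xi\omega_j\big|\,dt\le\lambda_j^{2/3}\log^Cn .
\end{gather*}
\end{propo}

\begin{proof}
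Put $R:=4L$. Let $\mathcal G_n$ be the event that the bound of Fact \ref{F4} holds, that $|\xi|\le\log n$, and that $M_R(W_j)\le\log n$ for all $j$. Its probability is controlled by (\ref{tail}).

Fix $j$ as in the statement. For $t\in J:=(-c_0/\lambda_j,c_0/\lambda_j)$, write $y=x_j+\ell_jt$ and $w(t):=f(y)/f_j$. Define
\[
\tilde Z:=\frac{\psi(y)}{\varepsilon_j},\qquad
\tilde G:=\frac{\sqrt n(\hat F_n-F)(y)}{\omega_j},\qquad
\tilde V:=\frac{\sqrt n(\mathbb F_n-F)(y)}{\omega_j},\qquad
\tilde H:=\frac{\sqrt n\,\mathcal H(y)}{\omega_j\ell_j}.
\]
By Fact \ref{F2} and (\ref{id}), $(\tilde Z,\tilde G,\tilde H)$ is a solution on $J$ with data $(\tilde V,a,b)$, where
\[
a=\frac{\kappa(y)}{\kappa_j},\qquad b=w\,\frac{e^{\psi(y)}-1}{\psi(y)} .
\]
Its knots are the changes of slope of $\hat\varphi_n$. Lemma \ref{L4} and (\ref{reg}) show that $a,b\in[1/2,2]$. They also provide knots beyond $\pm c_0/(2\lambda_j)$, hence beyond $\pm R$.

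By Fact \ref{F4} and (\ref{bridge}), uniformly on $J$,
\begin{equation}\label{V}
\tilde V(t)-\tilde V(0)=\int_0^t\sqrt w\,dW_j-\xi\omega_j\int_0^tw+O(\varepsilon_j\log n).
\end{equation}
We have $|(\sqrt w)'|\le C\lambda_j$ on $J$, whose length is $2c_0/\lambda_j$. Integration by parts in the stochastic integral thus gives $M_R(\tilde V)\le M:=C\log n$. So this solution is $(M,R)$-regular.

The solution for $V_2(t):=W_j(t)-\xi\omega_jt$, with coefficients $1$, is $(M,R)$-regular as well. By (\ref{shift}), its first component is $Z_j-\xi\omega_j$. Lemma \ref{L1} bounds both $|\tilde Z|$ and $|Z_j|$ by $CM^3$ on $[-R/2,R/2]$. On that interval, we therefore have
\[
|a-1|\le C\lambda_jR,\qquad|b-1|\le C\lambda_jR+C\varepsilon_jM^3,\qquad|\tilde V-\tilde V(0)-V_2|\le C(\lambda_jR^2+\varepsilon_j)\log n .
\]
The last bound follows from (\ref{V}) by the same integration by parts. Since $\varepsilon_j\le A\lambda_j^2$, Proposition \ref{P1} applies with $\eta=\lambda_j\log^Cn$. Its exponential term is negligible by (\ref{size}), because $R/M\ge c\log^2n$.

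It remains to observe that $e_n(y)=b\,\tilde Z\,\gamma_j/\gamma(y)$, which equals $(1+O(\lambda_j\log^Cn))\tilde Z$ for $0\le t\le L$.
\end{proof}

The next lemma provides the independence of the windows.

\begin{lem}\label{L5}
Let $\Psi$ be Lipschitz or equal to $|\cdot|^q$, and put $U_j:=\int_0^L\Psi(Z_j)\,dt$. Let $U_j^*$ and $\bar U_j$ be the conditional expectations of $U_j$ given the increments of $W_j$ on $[-L/4,5L/4]$ and on $[0,L]$ respectively. Then:
\begin{itemize}
\item the pairs $(\bar U_j,W_j(L))$ are independent and identically distributed;
\item the pairs $(U_j^*,\bar U_j)$ with even $j$ are independent, and so are those with odd $j$;
\item $\|U_j-U_j^*\|_2\le n^{-10}$ and $\|U_j-\bar U_j\|_2\le C$.
\end{itemize}
\end{lem}

\begin{proof}
The blocks have disjoint interiors. Since $\ell_{j+1}/\ell_j\to1$ uniformly, the enlarged blocks of equal parity are disjoint. This proves the first two points. By (\ref{loc}), the two norms are at most $CLe^{-c\sqrt L}$ and $C\int_0^Le^{-c\sqrt{\min(t,L-t)}}\,dt$ respectively.
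\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}

Fix a compact interval $I\subset\X$, a bounded Lipschitz function $\Psi$, and $\delta>0$. On $I$, the functions $\ell$ and $\lambda$ are of order $n^{-1/5}$. So the blocks contained in $I$ cover it up to a set of measure $O(Ln^{-1/5})$.

Let $\mathcal A_n$ be the event $\{\hh^2\le c_1\min_Ip^3\}$. On $\mathcal G_n\cap\mathcal A_n$, Proposition \ref{P3} gives
\[
\int_I\Psi(e_n(x))\,dx=\sum_{I_j\subset I}\ell_jU_j+o(1),
\]
with a deterministic bound for the error. By Lemma \ref{L5} and Markov's inequality, replacing $U_j$ by $U_j^*$ changes the sum by more than $\delta$ with probability $O(n^{-10})$.

The new sum has mean $\mathrm{Leb}(I)\,\E\Psi(Z(0))+o(1)$. We apply Hoeffding's inequality to its even and odd terms separately. Since $\sum(L\ell_j)^2=O(Ln^{-1/5})$, it deviates from its mean by more than $\delta$ with probability at most $4\exp(-c\delta^2n^{1/5}/L)$. Hence
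\[
\sum_n\P\Big(\mathcal A_n\cap\Big\{\Big|\int_I\Psi(e_n)-\mathrm{Leb}(I)\,\E\Psi(Z(0))\Big|>3\delta\Big\}\Big)<\infty .
\]
These events involve only the sample, so it does not matter that the coupling changes with $n$. By Fact \ref{F3}, almost surely $\mathcal A_n$ holds for all large $n$. The Borel--Cantelli lemma now gives $\int_I\Psi(e_n)\to\mathrm{Leb}(I)\,\E\Psi(Z(0))$ almost surely.

We apply this to all intervals with rational endpoints and to a countable convergence determining family of functions $\Psi$. Other intervals follow by approximation, and the portmanteau theorem concludes the proof. \qed

\section{Proof of Theorem \ref{T2}}\label{S6}

We first treat a weighted sum over the windows, with $\Psi=|\cdot|^q$ and any $q\ge1$.

\begin{propo}\label{P4}
Let $\beta$ be a bounded function on $\X$ with finitely many discontinuities. Put $\mu_1:=\int\beta f$ and $\mu_2:=\int\beta^2f$, and assume $\mu_2>0$. Then
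\[
\Xi_n:=\sum_j\beta_j\omega_j\int_0^L\big(\Psi(Z_j(t)-\xi\omega_j)-m_q\big)\,dt\ \to_d\ \mathcal N\big(0,\Sigma_q\mu_2-\alpha_q^2\mu_1^2\big),
\]
and the limiting variance is positive.
\end{propo}

\begin{proof}
Positivity follows from $\mu_1^2\le\mu_2$ and Proposition \ref{P2}. By dominated convergence,
\begin{equation}\label{riem}
L\sum_j\omega_j^2\to1,\qquad L\sum_j\beta_j\omega_j^2\to\mu_1,\qquad L\sum_j\beta_j^2\omega_j^2\to\mu_2 .
\end{equation}

\step{Step 1: the effect of the sample size}
Put $\delta_n:=n^{-1/20}$. With probability tending to one, $|\xi\omega_j|\le\delta_n$ for all $j$. Write $\Psi'(z)=q|z|^{q-1}\sgn z$. By convexity, for $|\theta|\le\delta_n$,
\[
|\Psi(z-\theta)-\Psi(z)+\theta\Psi'(z)|\le|\theta|\,D_n(z),\qquad D_n(z):=\Psi'(z+\delta_n)-\Psi'(z-\delta_n).
\]
Lemmas \ref{L2} and \ref{L3} give $\E D_n(Z(0))\to0$. So $\sum_j\omega_j^2\int_0^LD_n(Z_j)\to0$ in $L^1$. Therefore
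\[
\Xi_n=\sum_j\beta_j\omega_j(U_j-Lm_q)-\xi\sum_j\beta_j\omega_j^2\int_0^L\Psi'(Z_j)\,dt+o_\P(1).
\]

The factor of $\xi$ is an average over windows, and we claim that it tends to $\alpha_q\mu_1$ in $L^1$. Suppose first that $\Psi'$ is replaced by a bounded Lipschitz function $\Phi$. By Lemma \ref{L5}, the average then has variance $O(L\max_j\omega_j^2)+o(1)=o(1)$. By (\ref{riem}), its mean tends to $\mu_1\E\Phi(Z(0))$. The replacement costs at most $C\,\E|\Psi'-\Phi|(Z(0))$ in $L^1$, and this can be made arbitrarily small. The claim follows.

Moreover, by (\ref{bridge}) and (\ref{reg}),
\[
\xi-\sum_j\omega_jW_j(L)=\int\Big(\sqrt f-\sum_j\sqrt{f_j}\,\mathbf 1_{I_j}\Big)\,dW\to0\quad\text{in }L^2 .
\]

\step{Step 2: reduction to independent blocks}
We replace $U_j$ by $U_j^*$, which costs $O(n^{-9})$ in $L^2$. We then replace $U_j^*$ by $\bar U_j$. The differences $U_j^*-\bar U_j$ are centred and bounded in $L^2$, and they are independent within each parity class. So this second replacement costs $O((\sum_j\omega_j^2)^{1/2})=O(L^{-1/2})$. Together with Step 1, this gives
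\[
\Xi_n=\sum_j\omega_j\Big(\beta_j(\bar U_j-Lm_q)-\alpha_q\mu_1W_j(L)\Big)+o_\P(1).
\]
The summands are independent and centred. By Proposition \ref{P2} and Lemma \ref{L5}, $\Var\bar U_j=L(\Sigma_q+o(1))$ and $\Cov(\bar U_j,W_j(L))=L(\alpha_q+o(1))$. By (\ref{riem}), the variance of the sum tends to
\[
\Sigma_q\mu_2-2\alpha_q^2\mu_1^2+\alpha_q^2\mu_1^2 .
\]
The fourth moments of the summands add up to at most $CL^4\sum_j\omega_j^4\le CL^3n^{-1/5}$, which tends to $0$. Lyapunov's theorem applies.
\end{proof}

We now return to the estimator.

\step{Step 1: the central part}
By Fact \ref{F3}, the event $\mathcal G_n\cap\{\hh^2\le c_1n^{-3/4}\}$ has probability tending to one. On it, Proposition \ref{P3} applies to every block. Using (\ref{reg}) and $\omega=n^{1/10}\gamma\ell$, we obtain, for any fixed $q\ge1$,
\begin{equation}\label{blk}
n^{1/10}\int_{I_j}\gamma^q\big(|e_n|^q-m_q\big)=\gamma_j^{q-1}\omega_j\Big[\int_0^L\big(|Z_j-\xi\omega_j|^q-m_q\big)\,dt+O(\lambda_j^{2/3}\log^Cn)\Big].
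\end{equation}
By (\ref{id}) and (\ref{H}),
\[
\gamma\lambda^{2/3}=n^{-2/15}fp^{-8/15}k^{-1/15}\le Cn^{-2/15}fp^{-3/5}.
\]
Consequently
\begin{equation}\label{err}
\sum_j\omega_j\lambda_j^{2/3}\le Cn^{1/10}\int_T\gamma\lambda^{2/3}\le Cn^{-1/30}\int_0^1\big(u(1-u)\big)^{-3/5}\,du=O(n^{-1/30}).
\end{equation}
We sum (\ref{blk}) over $j$ with $q=1$, and apply Proposition \ref{P4} with $\beta=1$. This gives
\[
\sqrt n\int_T|\hf-f|-n^{1/10}m_1\int_T\gamma\ \to_d\ \mathcal N(0,\Sigma_1-\alpha_1^2).
\]

\step{Step 2: the tails}
We have $\gamma\le Cfp^{-2/5}$, and $T^c$ consists of two half-lines of total probability $O(n^{-1/4})$. Hence $\int\gamma<\infty$ and $n^{1/10}\int_{T^c}\gamma=O(n^{-1/20})$. Next,
\[
|\hf-f|\le(\hf^{1/2}-f^{1/2})^2+2f^{1/2}\,|\hf^{1/2}-f^{1/2}| .
\]
The Cauchy--Schwarz inequality and Fact \ref{F3} therefore give
\[
\sqrt n\int_{T^c}|\hf-f|\le\sqrt n\,\big(\hh^2+Cn^{-1/8}\hh\big)=O_\P(n^{-1/40}).
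\]
This proves the central limit theorem.

Finally, $\|\hf-f\|_1\le2\hh$. So $n^{2/5}\|\hf-f\|_1$ is bounded in $L^2$, by Fact \ref{F3}. It converges in probability to $m_1\int\gamma$, and hence its mean converges to the same limit. \qed

\section{Proof of Theorem \ref{T3}}\label{S7}

For large $n$, the interval $I$ is contained in $T$. The statistic of the theorem equals $n^{1/10}\int_I\gamma^q(|e_n|^q-m_q)$. We work on the event used for (\ref{blk}).

At most two blocks meet $I$ without being contained in it. By the first bound of Proposition \ref{P3}, each of them contributes $O(n^{-1/10}\log^Cn)$ to the statistic. Their terms in $\Xi_n$ obey the same bound.

For the other blocks meeting $I$, we sum (\ref{blk}). Since $\gamma^{q-1}$ is bounded on $I$, the errors are negligible by (\ref{err}). The statistic is therefore $\Xi_n+o_\P(1)$, with $\beta=\gamma^{q-1}\mathbf 1_I$. Proposition \ref{P4} gives the limit law and the positivity of its variance. \qed

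\begin{thebibliography}{99}
\bibitem{BRW} F. Balabdaoui, K. Rufibach and J.A. Wellner. Limit distribution theory for maximum likelihood estimation of a log-concave density. \emph{Ann. Statist.}, 37:1299--1331, 2009.
\bibitem{CS} M. Cule and R.J. Samworth. Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. \emph{Electron. J. Stat.}, 4:254--270, 2010.
\bibitem{DW} C.R. Doss and J.A. Wellner. Global rates of convergence of the MLEs of log-concave and $s$-concave densities. \emph{Ann. Statist.}, 44:954--981, 2016.
\bibitem{DR} L. D\"umbgen and K. Rufibach. Maximum likelihood estimation of a log-concave density and its distribution function: basic properties and uniform consistency. \emph{Bernoulli}, 15:40--68, 2009.
\bibitem{Durot} C. Durot. On the $L_p$-error of monotonicity constrained estimators. \emph{Ann. Statist.}, 35:1080--1104, 2007.
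\bibitem{GMZ} E. Gin\'e, D.M. Mason and A.Yu. Zaitsev. The $L_1$-norm density estimator process. \emph{Ann. Probab.}, 31:719--768, 2003.
\bibitem{G85} P. Groeneboom. Estimating a monotone density. In \emph{Proceedings of the Berkeley Conference in Honor of Jerzy Neyman and Jack Kiefer}, vol. II, 539--555. Wadsworth, 1985.
\bibitem{GHL} P. Groeneboom, G. Hooghiemstra and H.P. Lopuha\"a. Asymptotic normality of the $L_1$ error of the Grenander estimator. \emph{Ann. Statist.}, 27:1316--1347, 1999.
\bibitem{GJWa} P. Groeneboom, G. Jongbloed and J.A. Wellner. A canonical process for estimation of convex functions: the ``invelope'' of integrated Brownian motion $+t^4$. \emph{Ann. Statist.}, 29:1620--1652, 2001.
\bibitem{GJWb} P. Groeneboom, G. Jongbloed and J.A. Wellner. Estimation of a convex function: characterizations and asymptotic theory. \emph{Ann. Statist.}, 29:1653--1698, 2001.
\bibitem{HSS} Q. Han, B. Sen and Y. Shen. High-dimensional asymptotics of likelihood ratio tests in the Gaussian sequence model under convex constraints. \emph{Ann. Statist.}, 50:376--406, 2022.
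\bibitem{KS} A.K.H. Kim and R.J. Samworth. Global rates of convergence in log-concave density estimation. \emph{Ann. Statist.}, 44:2756--2779, 2016.
\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF. I. \emph{Z. Wahrsch. Verw. Gebiete}, 32:111--131, 1975.
\bibitem{KL} V.N. Kulikov and H.P. Lopuha\"a. Asymptotic normality of the $L_k$-error of the Grenander estimator. \emph{Ann. Statist.}, 33:2228--2255, 2005.
\bibitem{Sam} R.J. Samworth. Recent progress in log-concave density estimation. \emph{Statist. Sci.}, 33:493--509, 2018.
\bibitem{V} D. Varron. Some new almost sure results on the functional increments of the uniform empirical process. arXiv:1201.5516.
\bibitem{Walther} G. Walther. Detecting the presence of mixing with multiscale maximum likelihood. \emph{J. Amer. Statist. Assoc.}, 97:508--513, 2002.
\bibitem{Wid} K.-O. Widman. H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.}, 5:299--308, 1971.
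\bibitem{W} M. Wschebor. Sur les accroissements du processus de Wiener. \emph{C. R. Acad. Sci. Paris, S\'er. I}, 315:1293--1296, 1992.
\end{thebibliography}

\end{document}
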